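# Levine's comparison theorem over arbitrary fields and at the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levine proved that, over an algebraically closed field of characteristic zero, the constant functor from spectra to motivic spectra is fully faithful, and the weight zero homotopy of effective torsion spectra is topological. We determine all fields over which the constant functor is fully faithful. We then extend the second statement to the remaining case over algebraically closed fields: $p$-power coefficients in characteristic $p$. There the weight zero stable homotopy of a smooth variety equals its Suslin homology, is finite, and is dual to its tame cohomology. The proof gives the Suslin–Voevodsky theorem at the characteristic predicted by Hübner and Schmidt, for all separated schemes of finite type. Resolution of singularities is not used.

## 1. Introduction

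Let $c:\mathrm{Sp}\to\mathrm{SH}(k)$ be the constant functor. Its right adjoint is $\Gamma E=\operatorname{map}(\mathbb 1,E)$, so $\pi_n\Gamma E=\Pi_{n,0}E(k)$. For $k$ algebraically closed of characteristic zero, Levine [Le3] proved:

* **(L1)** $c$ is fully faithful. Equivalently, $\mathbb S\simeq\Gamma\mathbb 1$.
* **(L2)** If $k\subset\mathbb C$ and $E$ is effective, then $\Gamma E/m$ is the Betti realization of $E/m$.

### Previous results

Heller and Ormsby [HO] gave an equivariant version of (L1) for real closed fields. For algebraically closed fields of characteristic $p$, Wilson–Østvær [WØ] proved (L1) after inverting $p$, and Zargar [Za] proved an étale version of (L2) away from $p$. Bachmann–Burklund–Xu [BBX] computed the completed motivic stable stems of almost all fields away from the characteristic. Recently Bachmann and Hopkins [BH] computed the $p$-completed motivic stable stems in characteristic $p$, which settles the case of the sphere.

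For general varieties at the characteristic, (L2) has to my knowledge remained open even in its homological form, the Suslin–Voevodsky theorem [SV1]. Étale cohomology gives the right answer for smooth proper varieties (see [Ge]), but already fails for $\mathbb A^1$. The following results assume resolution of singularities.

* Geisser [Ge] proved finiteness of mod $p$ Suslin homology.
* Geisser–Schmidt [GS] identified it in degree one.
* Hübner [Hü] and Hübner–Schmidt [HS] proved homotopy invariance of tame cohomology with $p$-torsion coefficients.
* Hübner–Schmidt [HS, §16] constructed a map from tame to Suslin cohomology, and conjectured that it is an isomorphism.

The preprint [Ti] claims resolution in characteristic $p$. We do not use it.

### New results

**Theorem A.** *Let $k$ be any field. Then $c:\mathrm{Sp}\to\mathrm{SH}(k)$ is fully faithful if and only if $k$ has characteristic zero and no nontrivial abelian extension.*

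For example, (L1) holds over the solvable closure of $\mathbb Q$ and fails over $\mathbb Q^{\rm ab}$.

The main result is the next one. Write $M:\mathrm{SH}(k)\to\mathrm{DM}(k)$ for the motive functor and $(-)^\vee$ for the Pontryagin dual.

**Theorem B.** *Let $k$ be algebraically closed of characteristic $p>0$, and let $\Lambda=\mathbb Z/p^r$ with $r\ge1$.*

1. *For every effective $E\in\mathrm{SH}(k)$, the Hurewicz map $\Gamma E/p^r\to\operatorname{map}_{\mathrm{DM}}(\mathbb Z,ME)/p^r$ is an equivalence.*
2. *For every separated $k$-scheme $X$ of finite type there are natural isomorphisms of finite groups*
$$H_n^{\rm Sus}(X,\Lambda)^\vee\cong H^n_t(X/k,\Lambda)\cong\operatorname*{colim}_{\bar X}H^n_{\text{ét}}(\bar X,\Lambda).$$
*Here $H_t$ is the tame cohomology of [HS], and $\bar X$ runs over the compactifications of $X$.*

*In particular, for smooth $X$ and all $n$,*
$$\Pi_{n,0}(\Sigma^\infty X_+;\mathbb Z/p^r)(k)\cong H^n_t(X/k,\mathbb Z/p^r)^\vee .$$

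We also show unconditionally that $H^*_t(-/k,\Lambda)$ is $\mathbb A^1$-invariant, and is a birational invariant of smooth varieties. The starting point is a vanishing theorem.

**Theorem C.** *Let $k$ be perfect of characteristic $p>0$, and let $E\in\mathrm{SH}(k)$ be $1$-effective. For every smooth $U$, the $E$-cohomology groups of the perfection of $U$ are uniquely $p$-divisible. In particular $\Gamma E/p=0$.*

The case $E=\mathbb 1$ of Theorem B(1) is contained in [BH], and our proof is independent of theirs. In Theorem A, sufficiency follows after completion from [BBX], and failure in characteristic $p$ also follows from [Ba]. What Theorem A adds is the exact integral classification.

### Sources of the method

The plan of the proof of Theorem B is that of [SV1]. The Frobenius argument is modelled on the Kratzer–Hiller theorem on the $K$-theory of perfect rings. Section 4 uses relative Riemann–Zariski spaces [Te2], a version of Hübner's strongly étale topology [Hü], and the familiar reduction to valuation rings by blow-up descent. See [MRS] for related invariance results with coherent coefficients. Lemma 5.3 is Suslin's rigidity argument [Su], and an observation close to Lemma 5.2 appears in [ABV].

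## 2. Conventions and quoted results

Until §7 the field $k$ is perfect. Let $\mathrm{Sch}$ be the category of separated $k$-schemes of finite type, and $\mathrm{Sm}$ the subcategory of smooth ones.

Presheaves take values in spectra unless stated otherwise. Complexes are regarded as spectra, with $H^n=\pi_{-n}$. We evaluate a presheaf on a cofiltered limit of schemes with affine transition maps by taking the colimit.

A presheaf is *truncated* if its homotopy vanishes above a fixed degree. If a presheaf $G$ has zero homotopy sheaves and $P$ is a truncated sheaf, then $\operatorname{map}(G,P)=0$. A presheaf on $\mathrm{Sm}$ is *birational* if it inverts dense open immersions.

The $\mathbb A^1$-invariant Nisnevich sheaves on $\mathrm{Sm}$ are closed under colimits of presheaves. Let $L$ be the localization onto them. Let $\mathcal E_1$ be the localizing subcategory generated by the objects $L(X_+\wedge\mathbb G_m)$. Homotopy purity and a stratification of the complement give
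$$L(X/U)\in\mathcal E_1\quad\text{for }U\subset X\text{ dense open in }\mathrm{Sm}.\tag{2.1}$$

For $E\in\mathrm{SH}(k)$, let $\omega E$ be the presheaf $U\mapsto\operatorname{map}(\Sigma^\infty U_+,E)$. Both $\omega$ and the right adjoint $\mathrm{EM}$ of $M$ preserve colimits. We write $f_q$ and $s_q$ for effective covers and slices.

We use the following results.

**(F1)** (Levine [Le1]; see [Le2, Lemma 2.2].) The functor $\omega$ sends $1$-effective spectra into $\mathcal E_1$. The unit $\mathbb 1\to H\mathbb Z$ identifies $H\mathbb Z$ with $s_0\mathbb 1$.

**(F2)** (Morel [Mo, Cor. 6.43].) Both $\pi_0\Gamma\mathbb 1$ and the endomorphism ring of the $S^1$-spectrum $L(\mathbb G_m)$ equal $GW(k)$.

**(F3)** (Déglise [De].) If the Hopf map $\eta$ acts as zero on $E$, then the Nisnevich homotopy sheaves of $\omega E$ admit transfers.

**(F4)** (Voevodsky [MVW, Thm. 11.3].) A section of an $\mathbb A^1$-invariant presheaf with transfers that vanishes on a dense open subset vanishes Zariski locally.

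**(F5)** Consider the following two cases.

* *Framed case:* $X\in\mathrm{Sm}$, $\ \mathcal M(X)=\Sigma^\infty X_+$, $\ h(X)=\mathrm{Corr}^{\rm fr}(-,X)^{\rm gp}$.
* *Cycle case:* $X\in\mathrm{Sch}$, $\ \mathcal M(X)=\mathrm{EM}(M(X))$, $\ h(X)=\mathbb Z_{\rm tr}(X)$.

Here $\mathrm{Corr}^{\rm fr}(T,X)$ is the $E_\infty$-monoid of spans $T\leftarrow Z\to X$, with $Z\to T$ finite syntomic and with a trivialization of its cotangent complex in $K(Z)$.

In both cases there is a natural equivalence $Lh(X)\simeq\omega\mathcal M(X)$, and $\Gamma\mathcal M(X)\simeq|h(X)(\Delta^\bullet)|$ is connective. See [GP] and [EHKSY, §3.5] for the first case, and [MVW] and [Vo1] for the second.

**(F6)** (Temkin [Te1, Thm. 1.3.2].) Suppose $k$ has characteristic $p>0$. Let $S$ be integral and proper over $k$, and let $V\supset k$ be a valuation ring of $k(S)$. Then $\operatorname{Spec}V_{\rm perf}\to S$ factors through a smooth $k$-scheme.

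## 3. Frobenius and the proof of Theorem C

Suppose $k$ has characteristic $p>0$. For $n\in\mathbb Z$, let $X^{(n)}$ be the $n$-th Frobenius twist of $X$. Let $\varphi_X:X\to X^{(1)}$ be the relative Frobenius, so that $X_{\rm perf}=\lim_n X^{(-n)}$.

For a presheaf $G$ on $\mathrm{Sm}$, put $\sigma G(U)=G(U^{(-1)})$. Frobenius gives a natural map $\varphi_G:G\to\sigma G$, which is $\varphi_X$ when $G$ is represented by $X$. The functor $\sigma$ is an autoequivalence commuting with $L$. Put
$$G^{\rm perf}=\operatorname{colim}_n\sigma^nG,\qquad\text{so that}\qquad G^{\rm perf}(U)=G(U_{\rm perf}).$$
The functor $(-)^{\rm perf}$ preserves colimits and inverts every $\varphi_G$.

**Proposition 3.1.** *If $G\in\mathcal E_1$, then $G^{\rm perf}/p=0$.*

*Proof.* We may assume $G=L(X_+\wedge\mathbb G_m)$. Let $\theta$ be the $p$-th power map of $\mathbb G_m$. By (F2), it comes from an element of rank $p$ in $GW(\mathbb F_p)$. The augmentation ideal of this ring has square zero. Hence $(\theta-p)^2=0$, that is, $\theta^2=p(2\theta-p)$.

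By naturality of $\varphi$, the map $G\to\sigma^2G$ is $L(\varphi_X^2\wedge\theta^2)$. It is therefore divisible by $p$. It becomes an equivalence after applying $(-)^{\rm perf}$, so $p$ is invertible on $G^{\rm perf}$. ∎

Theorem C follows by (F1). Since $\Gamma H\mathbb Z=\mathbb Z$, applying it to $f_1\mathbb 1$ gives:
$$\Gamma\mathbb 1/p^r\simeq\Gamma H\mathbb Z/p^r=\mathbb Z/p^r,\qquad \pi_n\Gamma\mathbb 1\text{ is uniquely $p$-divisible for }n>0.\tag{3.1}$$

We need two elementary facts about Frobenius.

First, for a finite correspondence $w$ from $U\in\mathrm{Sm}$ to $X\in\mathrm{Sch}$,
$$\varphi_X\circ w=w^{(1)}\circ\varphi_U.\tag{3.2}$$
Indeed, a correspondence is determined by its zero-cycles over the geometric generic points $\operatorname{Spec}\Omega\to U$. On $\Omega$-points, $\varphi$ is transport of structure along the Frobenius automorphism of $\Omega$.

Second, a presheaf on $\mathrm{Sch}$ that inverts all $\varphi_X$ inverts all universal homeomorphisms, since these induce isomorphisms on perfections.

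## 4. Tame cohomology through compactifications

In §§4–6, $k$ is algebraically closed of characteristic $p$, and $\Lambda=\mathbb Z/p^r$. All schemes are quasi-compact and separated over $k$. We abbreviate $R\Gamma_{\text{ét}}(Y,\Lambda)$ to $R\Gamma(Y)$.

### 4.1. The presheaf $P$

A *model* of a morphism $X\to S$ is a factorization $X\to Y\to S$ with $Y\to S$ proper. Models form a cofiltered category. Define
$$P(X/S)=\operatorname{colim}_YR\Gamma(Y),\qquad P(X)=P(X/k).$$
This is a left Kan extension from proper morphisms, so it is a contravariant functor of the arrow $X\to S$. It lies in cohomological degrees $\ge0$. It has the following properties.

**(a)** If $X\to S'\to S$ with $S'\to S$ proper, then $P(X/S')=P(X/S)$. If $X\to S$ is proper, then $P(X/S)=R\Gamma(X)$.

**(b)** $P$ sends cofiltered limits of arrows with affine transition maps to colimits. Indeed, by [St, Tag 09ZR] and continuity of étale cohomology one may use only finitely presented models, and these spread out.

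**(c)** Suppose $X$ is open in a model $Y$. An *admissible blow-up* of $Y$ is the blow-up in a finitely generated ideal with zero locus $Y\setminus X$. Admissible blow-ups are cofinal among models [St, Tag 081T].

**(d)** On $\mathrm{Sch}$, $P$ inverts universal homeomorphisms. Indeed, twisting identifies the models of $X$ and $X^{(1)}$, and each $\varphi_Y$ is an equivalence on étale cohomology. So $P$ inverts $\varphi_X$.

**Lemma 4.1.** *For $X\to S$ in $\mathrm{Sch}$, the presheaf $S'\mapsto P(X_{S'}/S')$ on $S$-schemes is an étale sheaf.*

*Proof.* Filtered colimits commute with totalizations of complexes in degrees $\geq 0$. So by (b), and after changing $S$, it suffices to treat the small étale site of $S$. Choose a Nagata compactification $X\subset Y$ over $S$.

Let $S'\to S$ be étale, and let $W$ be an admissible blow-up of $Y_{S'}$. The map $W\to Y$ is flat over $X$. By Raynaud–Gruson flattening [RG, Thm. 5.2.2], there is an admissible blow-up $Y'\to Y$ over which the strict transform $W'$ is flat. Since $Y'_{S'}\to Y'$ is étale, the map $W'\to Y'_{S'}$ is flat. It is also proper and an isomorphism over a dense open subset, so it is an isomorphism.

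Thus the schemes $Y'_{S'}$ are cofinal among the models of $X_{S'}/S'$. Our presheaf is therefore the filtered colimit of the sheaves $S'\mapsto R\Gamma(Y'_{S'})$, and so it is a sheaf. ∎

**Lemma 4.2.** *Let $(S_i)$ be a cofiltered system in $\mathrm{Sch}_{/S}$, with limit $\mathfrak S$ in locally ringed spaces. Let $D$ be a finite limit of sheaves as in Lemma 4.1. If $D(B^{sh})=0$ for every local ring $B$ of $\mathfrak S$, then $\operatorname{colim}_iD(S_i)=0$.*

*Proof.* $D$ is a truncated étale sheaf with the continuity property (b). The localizations of $B$ at primes are again local rings of $\mathfrak S$. So all étale stalks of $D$ on $\operatorname{Spec}B$ vanish, and $D(B)=0$.

Pull the Zariski sheaves $D|_{S_i}$ back to the spectral space $\mathfrak S$ and take their colimit. Its stalks are the $D(B)$, so it is zero. Its cohomology is $\operatorname{colim}_iD(S_i)$, by [St, Tag 0A37] and the hypercohomology spectral sequence. ∎

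By a *compactification* of $X\in\mathrm{Sch}$ we mean a proper $k$-scheme $\bar X$ containing $X$ as the complement of an effective Cartier divisor. These are cofinal among the models of $X/k$. Let $\mathfrak X=\lim\bar X$. It is quasi-compact and surjects onto each $\bar X$.

**Lemma 4.3** (cf. [Te2]). *Let $B$ be a local ring of $\mathfrak X$, or the strict henselization of one. Let $\pi\in B$ be an equation of the boundary, and put $A=B[1/\pi]$, so that $X\times_{\bar X}\operatorname{Spec}B=\operatorname{Spec}A$.*

1. *$A$ is local, its maximal ideal $\mathfrak m$ lies in $B$, and $B/\mathfrak m$ is a valuation ring of $A/\mathfrak m$.*
2. *Every finitely generated ideal of $B$ containing a power of $\pi$ is principal.*
3. *If $B$ is strictly henselian, then $A$ is henselian.*

*Proof.* The element $\pi$ is a nonzerodivisor. Everything is clear if it is a unit, so assume it is not.

First let $B$ be a local ring of $\mathfrak X$. An ideal as in (2) extends to an ideal on some $\bar X$ with zero locus in the boundary. Blowing it up proves (2).

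Put $\mathfrak m=\bigcap_n\pi^nB$. Then $\mathfrak m=\pi\mathfrak m$, so $\mathfrak m$ is a proper ideal of $A$. If $b\notin\pi^nB$, then (2) and Nakayama's lemma give $(b,\pi^n)=(b)$, so $b$ is a unit of $A$. In the same way, of any two elements outside $\mathfrak m$, one divides the other. This proves (1).

Now pass to $B^{sh}$. By flatness, $\pi$ acts invertibly on $\mathfrak mB^{sh}$, so this is also an ideal of $B^{sh}[1/\pi]$. The quotients of the two rings by it are the valuation ring $(B/\mathfrak m)^{sh}$ and its fraction field.

The pair $(B^{sh},\mathfrak mB^{sh})$ is henselian, and this property depends only on the ideal as a nonunital ring [St, Tag 09XI]. So $B^{sh}[1/\pi]$ is henselian local, which gives (1) and (3). Statement (2) follows from (1), since $\mathfrak m\subset bB$ for every $b\in B\setminus\mathfrak m$. ∎

### 4.2. Blow-up descent and homotopy invariance

**Proposition 4.4.** *Let $X'\to X$ be a proper map in $\mathrm{Sch}$ that is an isomorphism outside a closed subscheme $Z\subset X$. Put $Z'=Z\times_XX'$. Then $P(X)\simeq P(X')\times_{P(Z')}P(Z)$.*

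*Proof.* Apply Lemma 4.2 to the system of compactifications and the total fibre of this square. By (a), it suffices to show that the square of the $P(-/B)$ is cartesian after base change to each $B$ as in Lemma 4.3.

Let $\mathfrak a\subset A$ be the ideal of $Z$. If $\mathfrak a=A$ there is nothing to prove. Otherwise $\mathfrak a\subset\mathfrak m\subset B$ and $\mathfrak a=\pi\mathfrak a$. By Lemma 4.3(2), $\operatorname{Spec}B$ and $\operatorname{Spec}B/\mathfrak a$ have no nontrivial admissible blow-ups. Hence
$$P(X_B/B)=R\Gamma(B),\qquad P(Z_B/B)=R\Gamma(B/\mathfrak a).$$

By Nagata's theorem, choose $Y$ proper over $B$ with $Y[1/\pi]=X'_B$. Let $\mathfrak j\subset\mathcal O_Y$ be a finitely generated ideal with zero locus $V(\pi)$, and put $Y'=\mathrm{Bl}_{\mathfrak j}Y$. Since $\mathfrak j$ contains a power of $\pi$, we have $\mathfrak a\mathfrak j^n=\mathfrak a\mathcal O_Y$ for all $n$. Comparing Rees algebras shows that $Y'_{B/\mathfrak a}$ is the blow-up of $Y_{B/\mathfrak a}$ in the image of $\mathfrak j$. Every admissible blow-up of $Y_{B/\mathfrak a}$ arises in this way, because $\mathfrak a\subset\pi^nB$ for all $n$.

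The proper map $Y'\to\operatorname{Spec}B$ is an isomorphism outside $V(\mathfrak a)$, since $V(\pi)\subset V(\mathfrak a)$. Proper base change gives
$$R\Gamma(B)\simeq R\Gamma(Y')\times_{R\Gamma(Y'_{B/\mathfrak a})}R\Gamma(B/\mathfrak a).$$
Now take the colimit over $\mathfrak j$ and use (c). ∎

**Proposition 4.5.** *$P(X)\simeq P(\mathbb A^1_X)$ for all $X\in\mathrm{Sch}$.*

*Proof.* Let $C(X/S)$ be the fibre of $P(X/S)\to P(\mathbb A^1_X/S)$. We use induction on $\dim X$. By (d), Proposition 4.4 and the inductive hypothesis, we may assume that $X$ is integral. For the same reason, $C(X/k)$ is unchanged by proper birational modifications of $X$.

Fix $\bar X$. Apply Lemma 4.2 to the system of all integral proper birational $S'\to\bar X$, with $D(S')=C(X_{S'}/S')$. Each $D(S')$ equals $C(X/k)$, and the local rings of the limit are valuation rings. So it suffices to show that $C(A/V)=0$, where $V$ is a strictly henselian valuation ring and $A=V[1/\pi]$ with $\pi\neq0$. Let $K$ be the fraction field of $V$.

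The valuative criterion gives $P(A/V)=R\Gamma(V)=\Lambda$. By (c), $P(\mathbb A^1_A/V)$ is the colimit of $R\Gamma(Y)$ over the admissible blow-ups $Y$ of $\mathbb P^1_V$. Each $Y$ is integral with generic fibre $\mathbb P^1_K$. In particular $H^0(Y)=\Lambda$.

The closed fibre of $Y$ is proper of dimension one [EGA IV, 14.3.10] over a separably closed field. Proper base change and the Artin–Schreier sequence give $H^i(Y)=0$ for $i\ge2$ [SGA 4, X.5.2].

Finally, let $Y'\to Y$ be a $\Lambda$-torsor. Its restriction to $\mathbb P^1_K$ comes from $K$. A $K$-point extends to a $V$-point of $Y$, over which the torsor is trivial. So the torsor is trivial on $\mathbb P^1_K$, and hence on the normal scheme $\mathbb A^1_A$. A section over $\mathbb A^1_A$ makes $Y'$ a model, on which the class of the torsor vanishes. Thus $H^1$ vanishes in the colimit. ∎

### 4.3. Identification with tame cohomology

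Call a $k$-algebra *$u$-local* if it is henselian local and its residue field is the fraction field of a strictly henselian valuation ring containing $k$. A finite algebra over a $u$-local ring is a finite product of $u$-local rings.

A family of étale maps $\{U_i\to X\}$ is a *$u$-cover* if every point of $X$ with values in a $u$-local ring lifts to some $U_i$. Nisnevich covers are $u$-covers. By the valuative criterion, so are all étale covers of proper $k$-schemes.

Let $x\in X$, and let $V\supset k$ be a valuation ring of $k(x)$. Write $\mathcal O_{x,V}$ for the ind-finite étale local extension of $\mathcal O^h_{X,x}$ with residue field $\operatorname{Frac}V^{sh}$. Every $u$-local point factors through some $\mathcal O_{x,V}$, so these rings give a conservative family of stalks.

Thus a $u$-cover is a family in which every pair $(x,V)$ has an unramified lift. A tame cover in the sense of [HS] is one in which every pair has a tamely ramified lift.

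**Proposition 4.6.** *On $\mathrm{Sch}$ we have $P\simeq R\Gamma_u(-,\Lambda)\simeq R\Gamma_t(-/k,\Lambda)$. Every $u$-cover has a finite subcover.*

*Proof.* **Step 1: refining covers.** Let $\{U_i\to X\}$ be a $u$-cover, and $B$ a local ring of $\mathfrak X$. By Lemma 4.3, $B^{sh}[1/\pi]$ is $u$-local, so its spectrum maps to some $U_i$ over $X$. This map spreads out to $W\times_{\bar X}X\to U_i$, where $W$ is an étale neighbourhood of the given point on some compactification.

Since $\mathfrak X$ is quasi-compact, finitely many such $W$ suffice. Pull them back to a common compactification. Then the cover is refined by $U=W\times_{\bar X}X$, for an étale surjection $W\to\bar X$ in $\mathrm{Sch}$. Covers of this form are stable under pullback.

**Step 2: $P$ is a $u$-sheaf.** It sends finite disjoint unions to products. Let $U_\bullet$ be the Čech nerve of a cover as in Step 1. By Lemma 4.1,
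$$P(X_{S'}/S')\to\operatorname{Tot}P((U_\bullet)_{S'}/S')$$
is a map of étale sheaves in the $\bar X$-scheme $S'$. It is an equivalence when $S'$ maps to $W$, because the cover then has a section. So it is an equivalence for $S'=\bar X$. By (a), this is the required descent.

**Step 3: $\Lambda\to P$ is a $u$-local equivalence.** This is clear on $H^0$. By Step 2 there are maps
$$R\Gamma_u(-,\Lambda)\to P\to R\Gamma_{\text{ét}}(-,\Lambda),$$
whose composite is the canonical map.

For $X$ affine and $n>0$, any class in $H^nP(X)$ comes from $H^nP(Y)=H^n_{\text{ét}}(Y,\Lambda)$ for a projective model $Y$. By Artin's theorem [Ar, Cor. 4.2], étale cohomology of $Y$ equals Čech cohomology. Étale covers of $Y$ are $u$-covers, so the class comes from $H^n_u(Y,\Lambda)$. It is therefore $u$-locally zero. As $P$ is a truncated sheaf, $P\simeq R\Gamma_u(-,\Lambda)$.

**Step 4: the tame site.** It suffices to show that a class $\alpha\in H^n_t(X/k,\Lambda)$ with $n>0$ vanishes in each stalk $\mathcal O_{x,V}$. It vanishes on some tame cover. The maximal tame extension of $\operatorname{Frac}V^{sh}$ is Galois of degree prime to $p$.

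After spreading out, $\alpha$ therefore vanishes on a $G$-torsor $U''\to U'$, where $|G|$ is prime to $p$ and $U'$ is an étale neighbourhood of $\operatorname{Spec}\mathcal O_{x,V}$. This torsor is a tame cover. By Hochschild–Serre, $H^n_t(U'/k,\Lambda)\to H^n_t(U''/k,\Lambda)$ is injective. So $\alpha$ vanishes on $U'$. ∎

## 5. Rigidity at the characteristic

**Lemma 5.1.** *Let $\tau$ be the étale topology or the $u$-topology. Let $U\to X$ be a $\tau$-cover with Čech nerve $U_\bullet$. In both cases of (F5), the map $|h(U_\bullet)|\to h(X)$ is an equivalence on $\tau$-stalks.*

*Proof.* Let $A$ be a $\tau$-stalk of the structure sheaf of a smooth scheme. Every finite $A$-scheme $Z$ is a disjoint union of $\tau$-local schemes. So $U(Z)\to X(Z)$ is surjective.

In the framed case, consider the fibre of $\mathrm{Corr}^{\rm fr}(A,U_\bullet)$ over a span $\operatorname{Spec}A\leftarrow Z\to X$. It is the Čech nerve of the nonempty set of lifts $Z\to U$, so its realization is contractible. Group completion preserves geometric realizations.

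In the cycle case we argue as in [MVW, Prop. 6.12]. The augmented complex at $A$ is a filtered colimit, over closed $Z\subset X_A$ finite over $A$, of the complexes of finite cycles on $U_\bullet\times_XZ\to Z$. A lift $Z\to U$ contracts each of these. ∎

**Lemma 5.2.** *Let $\tau$ be as above, and let $F$ be an $\mathbb A^1$-invariant presheaf of abelian groups with transfers. If $\alpha\in F(X)$ is $\tau$-locally zero on a dense open subset, then it is $\tau$-locally zero on $X$.*

*Proof.* Let $F_0\subset F$ consist of the $\tau$-locally zero sections. By Lemma 5.1, finite correspondences lift locally along $\tau$-covers. Hence $F_0$ is stable under transfers.

A quotient of an $\mathbb A^1$-invariant presheaf is $\mathbb A^1$-invariant, so (F4) applies to $F/F_0$. It shows that $\alpha$ lies in $F_0$ Zariski locally. Hence $\alpha\in F_0(X)$. ∎

**Lemma 5.3.** *Let $F$ be as in Lemma 5.2 and killed by a power of $p$. Then $F(k)\cong F(\Omega)$ for every algebraically closed field $\Omega\supset k$.*

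*Proof.* The map is injective because nonempty smooth $k$-schemes have rational points.

An element of $F(\Omega)$ has the form $x^*\alpha$, with $X$ smooth, affine and connected, $\alpha\in F(X)$ and $x\in X(\Omega)$. Choose $x_0\in X(k)$, and a smooth connected affine curve $C\to X_\Omega$ whose image contains $x$ and $x_0$.

By [SV1, Thm. 3.1], the degree zero part of $H_0^{\rm Sus}(C)$ is the group of $\Omega$-points of the generalized Jacobian with reduced modulus. This Jacobian is semiabelian, so the group is $p$-divisible. Hence $x^*\alpha=x_0^*\alpha$. ∎

**Lemma 5.4.** *Let $S$ be an integral proper $k$-scheme. There are a proper birational map $S'\to S$, a finite cover of $S'$ by nonempty open subsets $S'_i$, and factorizations $(S'_i)_{\rm perf}\to Y_i\to S$ with $Y_i$ smooth and connected.*

*Proof.* A valuation ring of $k(S)/k$ is the filtered colimit of the coordinate rings of affine neighbourhoods of its centres on modifications of $S$. So the factorization in (F6) spreads out to the perfection of such a neighbourhood. The Zariski–Riemann space is quasi-compact, so finitely many of these neighbourhoods suffice. Pull them back to a common modification. ∎

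**Theorem 5.5.** *Let $F$ be a birational $\mathbb A^1$-invariant presheaf with transfers, killed by a power of $p$. Then the map from the constant presheaf $F(k)$ to $F^{\rm perf}$ becomes an isomorphism after $u$-sheafification.*

*Proof.* The locally constant functions with values in $F(k)$ form a subpresheaf with transfers of $F$. Passing to the quotient, we may assume $F(k)=0$.

By (3.2), $F^{\rm perf}$ is again a birational $\mathbb A^1$-invariant presheaf with transfers. Its value on the separable closure of a function field is the value of $F$ on the algebraic closure. This is zero by Lemma 5.3. So by Lemma 5.2, every section of $F^{\rm perf}$ over a smooth scheme is étale locally zero.

Let $\alpha\in F^{\rm perf}(X)$ with $X$ connected. Apply Lemma 5.4 to a compactification $S$ of $X$. The preimage of $X$ in $Y_i$ is dense, so the pullback of $\alpha$ extends to $Y_i$ by birationality. This extension vanishes on an étale cover $Y_i'\to Y_i$.

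By topological invariance of the étale site, the pullback of $Y_i'$ to $(S'_i)_{\rm perf}$ is the perfection of an étale cover $W_i\to S'_i$. Then $W=\coprod_iW_i$ is an étale cover of the proper scheme $S'$, and hence a $u$-cover.

Choose a dense open $X_0\subset X$ over which $S'\to S$ is an isomorphism. Let $W_0\to X_0$ be the restricted $u$-cover. The map $(W_0)_{\rm perf}\to S$ factors through $\coprod_i Y'_i$, so $\alpha$ vanishes on $(W_0)_{\rm perf}$. Since $F^{\rm perf}$ inverts Frobenius, $\alpha$ vanishes on $W_0$. Lemma 5.2, now for the $u$-topology, shows that $\alpha$ is $u$-locally zero on $X$. ∎

**Corollary 5.6.** *For every $E\in\mathrm{SH}(k)$, the map from the constant presheaf $\Gamma E/p$ to $(\omega E)^{\rm perf}/p$ is an isomorphism on $u$-sheaves of homotopy groups.*

*Proof.* We have $\omega E=\omega f_0E$. By Theorem C we may replace $E$ by $s_0E$. Then $E/p$ receives no nonzero maps from $1$-effective spectra. In particular $\eta$ acts as zero on it, and $\omega(E/p)$ is birational by (2.1).

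The homotopy presheaves of $\omega(E/p)$ are birational and send disjoint unions to products, so they are Nisnevich sheaves. They are $\mathbb A^1$-invariant, are killed by $p^2$, and have transfers by (F3). Apply Theorem 5.5. ∎

## 6. Proof of Theorem B

### 6.1. Detecting equivalences

Call a map of presheaves on $\mathrm{Sm}$ a *$P$-equivalence* if $\operatorname{map}(-,P)$ inverts it. For presheaves of spaces, we first take suspension spectra. This class is closed under colimits and satisfies two-out-of-three. It contains:

1. mod $p$ equivalences, since $P$ is a $\Lambda$-module;
2. isomorphisms on $u$-sheaves of homotopy groups, by Proposition 4.6;
3. $L$-equivalences, by Propositions 4.5 and 4.6;
4. universal homeomorphisms, by (d), and hence all maps $\varphi_G$ and $G\to G^{\rm perf}$, since representables generate;
5. dense open immersions, by (2.1), Proposition 3.1 and items 1, 3 and 4.

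**Lemma 6.1.** *Let $E\to E'$ be a map in $\mathrm{SH}(k)$ with $\Gamma E$ and $\Gamma E'$ connective. If $\omega E\to\omega E'$ is a $P$-equivalence, then $\Gamma E/p\simeq\Gamma E'/p$.*

*Proof.* Let $C$ be the cofibre. Corollary 5.6 and items 1, 2 and 4 give
$$0=\operatorname{map}(\omega C,P)\simeq\operatorname{map}(\Gamma C,P(k))=\operatorname{map}(\Gamma C,\Lambda).$$
The spectrum $\Gamma C/p$ is connective. If it were nonzero, its lowest nonzero homotopy group would be killed by $p^2$ and so would admit a nonzero map to $\Lambda$. This contradicts the displayed vanishing. ∎

**Lemma 6.2.** *In both cases of (F5), $h(X)\to h(X^{(1)})$ is a $P$-equivalence for affine $X$.*

*Proof.* In the cycle case this map is $\varphi_{h(X)}$, by (3.2).

In the framed case we first treat the map of presheaves of spaces
$$\mathrm{Corr}^{\rm fr}(-,X)\to\mathrm{Corr}^{\rm fr}(-,X^{(1)}).$$
Both lie over $\mathrm{Corr}^{\rm fr}(-,\operatorname{Spec}k)$. Write this base as a colimit of smooth schemes $T$, each carrying a finite locally free $Z\to T$. The pullback of our map to $T$ is the map of Weil restrictions
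$$R_ZX\to R_ZX^{(1)},\qquad R_ZX=\underline{\mathrm{Hom}}_T(Z,X_T).$$
These schemes are smooth and affine over $T$. Colimits of presheaves are universal, so it suffices to show that this map is a $P$-equivalence.

By items 4 and 5, we may replace $T$ by a dense open subset or by $T^{(-n)}$. Over a perfect field, the reduction of a finite scheme is étale. So we may assume there is a chain of square-zero thickenings
$$Z_0\subset Z_1\subset\dots\subset Z_m=Z$$
of finite locally free $T$-schemes, with $Z_0$ étale over $T$.

Since $X$ is smooth, each $R_{Z_{i+1}}X\to R_{Z_i}X$ is a torsor under a vector bundle, and hence an $L$-equivalence. The same holds for $X^{(1)}$. So we may assume $Z=Z_0$. Then, étale locally on $T$, our map is the product of $T$ with a Cartesian power of $\varphi_X$. It is therefore a universal homeomorphism, and item 4 applies.

The result also holds for all powers $\mathrm{Corr}^{\rm fr}(-,X)^j=\mathrm{Corr}^{\rm fr}(-,X^{\sqcup j})$. The spectrum associated with an $E_\infty$-monoid $N$ is $\operatorname{colim}_n\Sigma^{-n}\Sigma^\infty B^nN$, and $B^nN$ is functorially a colimit of powers of $N$. This gives the claim for $h$. ∎

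### 6.2. Smooth schemes and effective spectra

For a spectrum $N$, let $N^\vee$ be its Brown–Comenetz dual, so that $\pi_{-n}(N^\vee)=(\pi_nN)^\vee$. In either case of (F5), define
$$J(X)=(\Gamma\mathcal M(X)/p^r)^\vee .$$
This presheaf is truncated, and $J(k)=\Lambda$ by (3.1).

**Proposition 6.3.** *$J$ is a $u$-sheaf and inverts every $\varphi_X$. The map $P=R\Gamma_u(-,\Lambda)\to J$ induced by $J(k)=\Lambda$ is an equivalence on $\mathrm{Sm}$.*

*Proof.* Clearly $J$ sends finite disjoint unions to products. Let $U\to X$ be a $u$-cover. By (F5) and Lemma 5.1, the map $|\mathcal M(U_\bullet)|\to\mathcal M(X)$ satisfies the hypotheses of Lemma 6.1. So $J$ is a $u$-sheaf.

Lemmas 6.1 and 6.2 show that $J$ inverts $\varphi_X$ for affine $X$. Zariski descent gives this for all $X$.

The functors $(\Gamma(-)/p^r)^\vee$ and $(\Gamma\,\mathrm{EM}\,M(-)/p^r)^\vee$ send colimits in $\mathrm{SH}(k)$ to limits, so they are representable. Hence, in both cases, $J|_{\mathrm{Sm}}=\omega E$ for some $E\in\mathrm{SH}(k)$.

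Since $J=J^{\rm perf}$, Corollary 5.6 shows that $p$ acts invertibly on the $u$-homotopy sheaves of the cofibre of $\Lambda\to J|_{\mathrm{Sm}}$. These sheaves are killed by a power of $p$, so they vanish. Thus $P\to J$ is a map of truncated sheaves on $\mathrm{Sm}$ that is an isomorphism on homotopy sheaves. It is an equivalence. ∎

**Proof of Theorem B(1).** The dual of the Hurewicz map is a map from the cycle version of $J$ to the framed version. It is an equivalence on $\operatorname{Spec}k$, by (3.1). By Proposition 6.3, both versions are the $u$-sheafification of their value on $\operatorname{Spec}k$. So the Hurewicz map is an equivalence mod $p^r$ for every $\Sigma^\infty X_+$. Both sides preserve colimits, so it is an equivalence for every effective spectrum. ∎

### 6.3. Singular schemes and finiteness

**Proof of Theorem B(2).** Let $J$ be the cycle version, so that $H^nJ(X)=H_n^{\rm Sus}(X,\Lambda)^\vee$. By Proposition 4.6, it remains to prove that $P\to J$ is an equivalence on $\mathrm{Sch}$ and that the groups are finite.

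Let $\tau$ be the topology on $\mathrm{Sch}$ generated by $u$-covers, cdh covers and universal homeomorphisms. By (d) and Propositions 4.4 and 4.6, $P$ is a $\tau$-sheaf.

Lemma 5.4 and induction on dimension show that every $X$ has a $\tau$-cover by maps that factor through smooth schemes. Therefore:

$(*)$ *A presheaf on $\mathrm{Sch}$ that vanishes on $\mathrm{Sm}$ has zero $\tau$-homotopy sheaves.*

Let $G$ be a presheaf on $\mathrm{Sch}$. Apply $(*)$ to the cofibre of the map from the left Kan extension of $G|_{\mathrm{Sm}}$ to $G$. This gives
$$\operatorname{map}_{\mathrm{Sch}}(G,P)\simeq\operatorname{map}_{\mathrm{Sm}}(G|_{\mathrm{Sm}},P).$$

The presheaf $\mathbb Z_{\rm tr}(X)$ is the restriction to $\mathrm{Sm}$ of the presheaf $c_{\rm equi}(X/k,0)$ of relative cycles. For a square as in Proposition 4.4, the sequence of these presheaves
$$0\to\mathbb Z_{\rm tr}(Z')\to\mathbb Z_{\rm tr}(Z)\oplus\mathbb Z_{\rm tr}(X')\to\mathbb Z_{\rm tr}(X)\to0$$
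is exact after cdh sheafification [SV2, Thm. 4.2.9 and Prop. 4.3.3]. So $h(Z)\sqcup_{h(Z')}h(X')\to h(X)$ is a $P$-equivalence. By Lemma 6.1, $J$ sends the square to a cartesian square.

Together with Proposition 6.3, this shows that $J$ is a $\tau$-sheaf. The fibre of $P\to J$ is then a truncated $\tau$-sheaf that vanishes on $\mathrm{Sm}$. By $(*)$ it is zero.

For finiteness, descend $X$ to a scheme $X_0$ over a countable algebraically closed subfield $k_0\subset k$. Over $k_0$, the group $H^nP(X_0)$ is a countable filtered colimit of finite groups, so it is countable. It is also the dual of $H_n^{\rm Sus}(X_0,\Lambda)$. An infinite $\Lambda$-module has uncountable dual, so $H_n^{\rm Sus}(X_0,\Lambda)$ is finite.

Finally, apply Lemma 5.3 over $k_0$ to the presheaf
$$U\mapsto H_n\big(\mathbb Z_{\rm tr}(X_0)(U\times\Delta^\bullet)\otimes\Lambda\big).$$
It gives $H_n^{\rm Sus}(X_0,\Lambda)\cong H_n^{\rm Sus}(X,\Lambda)$. ∎

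## 7. Proof of Theorem A

Since $c$ and $\Gamma$ preserve colimits, $c$ is fully faithful if and only if $\mathbb S\to\Gamma\mathbb 1$ is an equivalence.

If $k$ has characteristic $p$, then $c$ factors through $\mathrm{SH}(\mathbb F_p)$. By (3.1) it kills the nonzero $p$-torsion of $\pi_{2p-3}\mathbb S$, so it is not faithful.

From now on $k$ has characteristic zero. The spectrum $\Gamma\mathbb 1$ commutes with filtered colimits of fields. We use three further results.

* **Slices** ([Le3, §8], [RSØ]). Let $A_{s,q}=\operatorname{Ext}^{s,2q}_{MU_*MU}(MU_*,MU_*)$, which is finite for $q>0$. Naturally in $k$,
$$\pi_n\Gamma s_q\mathbb 1\cong\bigoplus_sH^{2q-s-n}(k,A_{s,q}(q)).\tag{7.1}$$
* **Norm residue theorem** [Vo2]. The group $H^i(k,\mathbb Z/m(q))$ equals $H^i_{\text{ét}}(k,\mu_m^{\otimes q})$ for $i\le q$, and is zero for $i>q$. Moreover $H^i_{\text{ét}}(k,\mu_m^{\otimes i})=K_i^M(k)/m$.
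* **Convergence** [Le2, Thm. 4 and §7]. If $k$ has finite cohomological dimension, then for fixed $n$ and $q$ the map $\pi_n\Gamma f_N\mathbb 1\to\pi_n\Gamma f_q\mathbb 1$ is zero for $N\gg0$. This applies whenever $k$ has finite transcendence degree over $\mathbb Q(\sqrt{-1})$.

**Sufficiency.** Suppose $k$ has no nontrivial abelian extension. Then $k$ contains all roots of unity, and $k^\times$ is divisible by Kummer theory. Both properties pass to subfields that are algebraically closed in $k$. So we may assume $k$ has finite transcendence degree.

We have $K_i^M(k)/m=0$ for $i>0$. Hence $H^i(k,\mathbb Z/m(q))$ vanishes for $i\ne0$, and equals $\mu_m^{\otimes q}$ for $i=0$. By (7.1), extension of scalars to $\bar k$ is an equivalence on $\Gamma s_q\mathbb 1$ for $q>0$. For $q=0$ both sides are $\mathbb Z$. By convergence it is an equivalence on $\Gamma\mathbb 1$. Now apply (L1) over $\bar k$.

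**Necessity.** Suppose $\Gamma\mathbb 1\simeq\mathbb S$. By (F2), $GW(k)=\mathbb Z$, so $k$ has no quadratic extension. In particular $\sqrt{-1}\in k$.

Let $\ell$ be an odd prime. We construct a natural surjection
$$\pi_{2\ell-4}(\Gamma\mathbb 1)_{(\ell)}\twoheadrightarrow H^1_{\text{ét}}(k,\mathbb Z/\ell)\tag{7.2}$$
for every field containing $\mathbb Q(\sqrt{-1})$. By passage to colimits, it suffices to do so for finitely generated fields, where convergence applies. Localize everything at $\ell$.

The cobar complex for $BP$ shows that $A_{s,q}=0$ unless $q=j(\ell-1)$ with $s\le j$. For $j=1$ the only nonzero group is $A_{1,\ell-1}=\mathbb Z/\ell$ (see [Ra, §4.4]). Since $2\ell-4>0$, it follows that
$$\pi_{2\ell-4}\Gamma\mathbb 1=\pi_{2\ell-4}\Gamma f_{\ell-1}\mathbb 1 .$$

For $j\geq2$, the summand of (7.1) indexed by $s$ vanishes unless
$$n\ge q-s\ge j(\ell-2)\ge2\ell-4 .$$
So $\pi_{2\ell-5}\Gamma s_q\mathbb 1=0$ for all $q\ge\ell$. By convergence, $\pi_{2\ell-5}\Gamma f_\ell\mathbb 1=0$. Therefore $\pi_{2\ell-4}\Gamma f_{\ell-1}\mathbb 1$ surjects onto
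$$\pi_{2\ell-4}\Gamma s_{\ell-1}\mathbb 1=H^1_{\text{ét}}(k,\mu_\ell^{\otimes(\ell-1)})=H^1_{\text{ét}}(k,\mathbb Z/\ell).$$
This gives (7.2).

The first $\ell$-torsion in $\pi_*\mathbb S$ lies in degree $2\ell-3$. So for our field $k$ the source of (7.2) is zero. Thus $k$ has no cyclic extension of prime degree, and hence no nontrivial abelian extension. ∎
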